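# Moment polytopes and the Hodge index theorem for integrable systems with monodromy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Semi-toric systems have convex moment polygons in spite of their monodromy. We construct convex moment polytopes for almost-toric systems in any dimension, with no global circle action. The base must be a ball, and the symplectic class must satisfy a Hodge index inequality, which is automatic for rational classes and is necessary in the non-degenerate case. We also determine all the polytopes of a given system. The proofs rest on a classification of manifolds up to piecewise $GL(n,\mathbb Z)\ltimes\mathbb R^n$ homeomorphism.

**Keywords:** moment polytope, almost-toric, monodromy, Hodge index theorem, Ehrhart polynomial.

**Math. Class.:** 53D20, 37J35, 52B20, 52B45, 57Q25.

## 1. Introduction

The image of the momentum map of a Hamiltonian torus action on a closed connected manifold is a convex polytope [A, GS]. For an integrable system with focus-focus singularities the torus action exists only locally. Vũ Ngọc [V] found that convexity survives in dimension four if one integral generates a circle action: after cutting the base along vertical lines, the action variables map it homeomorphically onto a convex polygon. These polygons led to the classification of semi-toric systems [PV].

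The circle action is what makes the cuts parallel. In dimension four, nodal slides and base diagrams partly replace it [Sy, LS]. In dimension $2n$, Ratiu, Wacheux and Zung [RWZ] proved that the base is geodesically convex when there is a global $\mathbb T^{n-1}$-action. They also showed that geodesic convexity can fail in general, even locally. We prove here that the polytopes nevertheless persist.

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n\ge4$, with an almost-toric momentum map. Let $\pi:M\to B$ be the projection to the space of leaves. A *moment polytope* is a convex polytope $P\subset\mathbb R^n$ with a homeomorphism $f:B\to P$ which is piecewise given by action variables (Definition 2.5). Thus $f\circ\pi$ is continuous, its fibres are the leaves, and away from finitely many flat cuts it generates a free $\mathbb T^n$-action. This forces $B$ to be a PL ball.

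Let $U_\omega\subset H^2(M;\mathbb R)$ be the smallest subspace which is defined over $\mathbb Q$ and contains $[\omega]$. On it, put $q_\omega(a)=\int_M a^2[\omega]^{n-2}$.

**Theorem (Theorem 5.6).** *Suppose that $B$ is a PL ball. If $q_\omega$ has signature $(1,\dim U_\omega-1)$, then the system has a moment polytope. Conversely, if it has one, then $q_\omega$ has exactly one positive square.*

The signature condition holds whenever $[\omega]$ is proportional to a rational class. It also holds if $M$ is Kähler with $h^{2,0}=0$, or if $n=2$. Nothing is assumed about the monodromy group.

The base is a polyhedron with rational slopes and real lengths. To such a polyhedron $X$ we attach a *counting polynomial* $E_X$ in the symmetric algebra of $\mathbb R$ over $\mathbb Q$. For rational $X$ this is the Ehrhart polynomial of its sufficiently divisible dilates.

**Theorem (Corollary 4.4 and Theorem 5.5).** *Two polyhedral $n$-balls are related by a piecewise $GL(n,\mathbb Z)\ltimes\mathbb R^n$ homeomorphism if and only if their counting polynomials agree. A ball is so related to a convex polytope if and only if the leading form of its counting polynomial has Lorentzian Hessian.*

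In particular, the moment polytopes of a system are exactly the convex polytopes $P$ with $E_P=E_B$.

Piecewise integral structures on such bases appear in [KS]. For integer translations, polygons were treated by Greenberg [G]. Haase and McAllister [HM] showed that rational polytopes with the same Ehrhart function are equidecomposable after dilation, and [LTT] removes the dilation for lattice polytopes. These equidecompositions need not be continuous. Henriques and Pak [HP] constructed continuous PL maps which preserve volume, but not the lattice. We need continuity, the lattice, and irrational lengths together. The last of these is the source of the obstruction to convexity.

## 2. Almost-toric momentum maps

### 2.1 Integral polyhedra

A *polytope* is a compact subset of some $\mathbb R^N$ defined by finitely many inequalities $\langle u,x\rangle\ge c$, with $u\in\mathbb Z^N$ and $c\in\mathbb R$. A *polyhedron* is a finite union of polytopes. A continuous map is *integral* if, on each cell of some subdivision, it has the form $x\mapsto Ax+c$ with $A$ an integer matrix and $c$ real. The numbers $c$ are called the *constants*. An *isomorphism* is an integral bijection with integral inverse.

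A *manifold* will mean a polyhedron which is a PL manifold, possibly with boundary. All volumes are normalised by the lattice.

Integral functions are stable under sums, $\min$ and $\max$, and their slopes may be arbitrarily large. There are therefore integral bump functions, and polyhedra glued along subpolyhedra embed again in some $\mathbb R^N$. Any non-negative integral function is a finite sum of non-negative ones with small supports and small maxima. Any two decompositions into non-negative functions have a common refinement, as in every lattice-ordered group.

Let $\Lambda\subset\mathbb R$ be a finite-dimensional $\mathbb Q$-subspace containing the constants of a polyhedral complex $X$. Let $\iota\in\operatorname{Hom}_{\mathbb Q}(\Lambda,\mathbb R)$ be the inclusion. For $\theta$ near $\iota$, applying $\theta$ to all constants gives a complex $X^\theta$. It has the same combinatorial type, because this type is governed by $\mathbb Q$-linear equations and strict inequalities. Isomorphisms deform in the same way.

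**Proposition 2.1.** *There is a basis $\varepsilon_1,\dots,\varepsilon_r>0$ of $\Lambda$ such that a subdivision of $X$ is isomorphic to a subcomplex of $\varepsilon_1\Delta_1\times\dots\times\varepsilon_r\Delta_r$, where the $\Delta_i$ are standard simplices.*

*Proof.* As $\theta$ runs over a small rational cone around $\iota$, the $X^\theta$ form a rational conical complex over that cone. We apply the semistable reduction theorem of [ALT]. It says that, after subdividing the base, passing to a sublattice of finite index there, and subdividing the source, the following holds. All cones are unimodular, and each cone, with its lattice, maps onto a cone of the base with its lattice.

The fibres are compact, so primitive generators map to primitive generators. The point $\iota$ lies in no rational hyperplane, so it is interior to a maximal cone. Take the $\varepsilon_i$ to be its coordinates in that cone. ∎

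Write $[a]$ for $a\in\Lambda$ viewed as the linear form $\theta\mapsto\theta(a)$. Then $\operatorname{Sym}\Lambda$ is the ring of rational polynomials in $\theta$.

**Definition 2.2.** The *counting polynomial* $E_X\in\operatorname{Sym}\Lambda\subset\operatorname{Sym}_{\mathbb Q}\mathbb R$ is determined by
$$E_X(k\theta)=\#\,(kX^\theta\cap\mathbb Z^N)$$
for rational $\theta$ near $\iota$ and sufficiently divisible $k$.

It exists by Proposition 2.1. Indeed, if there are $f_a$ cells whose factors have dimensions $a=(a_1,\dots,a_r)$, then
$$E_X=\sum_a f_a\prod_i\binom{[\varepsilon_i]-1}{a_i}.\tag{1}$$
It is invariant under isomorphisms, and it determines the numbers $f_a$.

For an $n$-manifold, the part of degree $n$ is $V_X(\theta)=\operatorname{vol}X^\theta$. The part of degree $n-1$ is half the volume of $\partial X^\theta$, and the constant term is the Euler characteristic. By reciprocity [Mac],
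$$E_{\partial X}(\theta)=E_X(\theta)-(-1)^nE_X(-\theta).\tag{2}$$

**Lemma 2.3.** *An $n$-manifold is locally isomorphic to $\mathbb R^{n-1}\times\mathbb R_{\ge0}$.*

*Proof.* Subdivide the tangent cone at a point into unimodular cones. They form the cone over a combinatorial sphere or ball $L$. A stellar subdivision of $L$ does not change this cone up to isomorphism: send the new generator to the sum of the generators of the subdivided face. By the Alexander–Newman theorem [Li], $L$ is stellar equivalent to the boundary of a cross-polytope, or to a half of it. ∎

### 2.2 The base

A momentum map $M\to\mathbb R^n$ is *almost-toric* if its singularities are non-degenerate and have no hyperbolic block. We include Zung's non-splitting condition in the definition. We use two standard facts about a point $b\in B$; see [Z] and [RWZ, §§4–5].

1. Near $b$ there are continuous coordinates $F_i,G_i,L_j$, vanishing at $b$, which identify $B$ with a neighbourhood of $0$ in $\{L_1,\dots,L_e\ge0\}$. The $F_i$ and $L_1,\dots,L_e$ are the smooth actions of the vanishing cycles. Each such cycle vanishes only over the zero set of its action. All the coordinates are actions outside one half of each hypersurface $F_i=0$.
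2. The form $\omega$ is exact near $\pi^{-1}(b)$. Restriction identifies $H^1(\pi^{-1}(b);\mathbb R)$ with the classes on a nearby regular torus which kill the vanishing cycles.

The complement of the half-hypersurfaces in 1 is connected. After a rational linear change, the coordinates are therefore a basis of action variables on all of it. We call the result an *action chart*.

Let $\Lambda_\omega$ be the $\mathbb Q$-span of the periods of $\omega/2\pi$. Applying $\theta$ to these periods gives a class $\omega_\theta$. The map $\theta\mapsto\omega_\theta$ is an isomorphism from $\operatorname{Hom}_{\mathbb Q}(\Lambda_\omega,\mathbb R)$ to $U_\omega$.

**Proposition 2.4.** *The action charts make $B$ a manifold with constants in $\Lambda_\omega$, and*
$$V_B(\theta)=\frac1{n!}\int_M\omega_\theta^{\,n}.$$

*Proof.* **1.** The map $\partial C\mapsto\frac1{2\pi}\int_C\omega\in\mathbb R/\Lambda_\omega$ extends to a homomorphism $\chi$ on all smooth 1-cycles. Normalise the action of each cycle $\gamma$ to be congruent to $\chi(\gamma)$. The action of a vanishing cycle then takes a value in $\Lambda_\omega$ where the cycle vanishes.

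Consider two action charts near a point. The hyperplanes $F_i=0$ of the first cut a small cube into convex pieces. The vanishing actions of the second are affine on these pieces, and their zero sets cut them further. On each resulting piece the transition map lies in $GL(n,\mathbb Z)\ltimes\Lambda_\omega^n$. So the transition maps are isomorphisms. Finitely many bump functions and truncated coordinates now embed $B$ as a polyhedron with constants in $\Lambda_\omega$.

**2.** Triangulate $B$ with vertices over $\Lambda_\omega$; the slopes need not be rational here. Arrange that each vertex star lies in an action chart, and that the hyperplanes $F_i=0$ and $L_j=0$ ($j\le e$) of this chart meet it in subcomplexes. Such a hyperplane meets the open star of $v$ only if it contains $v$.

On each simplex at $v$, normalise the actions to vanish at $v$. By the last observation, these normalisations agree across the walls, and they give the value zero to a cycle where it vanishes. By fact 2 they are, locally on the open star, the periods of a primitive $\alpha_v$ of $\omega/2\pi$, unique modulo exact forms.

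The Čech cocycle $\alpha_v-\alpha_w$ represents $\pm[\omega]/2\pi$ in the term $H^1(B,R^1\pi_*\mathbb R)$ of the Leray spectral sequence. On a regular torus over a simplex containing $v$ and $w$, it equals the vector $w-v$. Extend $\theta$ to a $\mathbb Q$-linear map of $\mathbb R$ and apply it to the coefficients. This gives a cocycle for $\pm\omega_\theta$.

The spectral sequence is multiplicative. A Čech $n$-cochain supported on one simplex evaluates on $M$ by integration over a torus above that simplex. So the simplex $v_0\dots v_n$ contributes
$$\pm\det\big(\theta(v_1-v_0),\dots,\theta(v_n-v_{n-1})\big)$$
to $\int\omega_\theta^n$. The symplectic orientation makes each contribution positive at $\theta=\iota$. Their sum is $n!\operatorname{vol}B^\theta$. ∎

**Definition 2.5.** A *moment polytope* is a polytope $P\subset\mathbb R^n$ together with an isomorphism $B\to P$.

The polygons of [V] are examples.

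## 3. Layers

In this section $X$ and $Y$ are connected $n$-manifolds, $n\ge2$, whose boundaries are identified. We write $X\cong Y$ for an isomorphism which respects this identification.

A *profile* is a compactly supported integral function $\sigma\ge0$ on $\mathbb R^{n-1}$. A *site* for $\sigma$ is an open embedding $e$ into $\operatorname{int}X$ of a neighbourhood of $Q\times\{0\}\subset\mathbb R^n$, where $Q$ is a cube containing the support of $\sigma$ in its interior. To *insert* $\sigma$ at $e$ is to cut $X$ along $e(Q\times\{0\})$ and glue in $\{0\le y\le\sigma(x)\}$.

Insertion lengthens the vertical segments by $\sigma$. So the site may be moved to a parallel level without changing the result, and insertions at parallel levels add.

**Lemma 3.1.** *Let $U\subset\operatorname{int}X$ be open and connected. Let $e:O\to U$ and $e':O'\to U$ be embeddings of open subsets of $\mathbb R^n$, with $O$ connected. Let $K\subset O$ be compact and $q\in O'$. There are $\delta>0$ and a map $R$, equal to the identity or to the reflection in the last coordinate, with the following property. For each $p\in K$, some compactly supported automorphism $g$ of $U$ satisfies*
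$$g(e(p+z))=e'(q+Rz)\quad\text{for }|z|\le\delta .$$

*Proof.* In a coordinate plane $(x_i,x_j)$, consider small concentric squares parallel to the axes. Along each side, the half-width $r$ and the arc length are integral affine coordinates, and the perimeter is $8r$. Let $\varphi$ be an integral function of $r$ and of the other $n-2$ coordinates, with small support away from $r=0$. Moving each point along its square through the arc $\varphi$ is an automorphism.

Choose the centre so that $p$ is the midpoint of a side parallel to the $x_i$-axis. Near $p$ the map is $x_i\mapsto x_i+\varphi$. Taking $\varphi$ constant there gives all small translations along this axis, on a fixed neighbourhood of $p$. Taking $\varphi=\pm(x_j-p_j)$ gives the germs of generators of $SL(n,\mathbb Z)$.

By compactness, translations carry a neighbourhood of uniform size of any $p\in K$ to a neighbourhood of one fixed point of $O$. Now join $e$ to $e'$ by a chain of connected charts. Consecutive charts differ by an element of $GL(n,\mathbb Z)\ltimes\mathbb R^n$ near a generic point of their overlap. So translations and shears carry the germ of $e$ to that of $e'$, up to $R$. ∎

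Given any profile $\sigma$, decompose it into profiles with small supports and insert these at disjoint sites. Call the result $X+\sigma$.

**Proposition 3.2.** *Up to $\cong$, the manifold $X+\sigma$ does not depend on the choices. Hence $(X+\sigma)+\sigma'\cong X+(\sigma+\sigma')$.*

*Proof.* Using a common refinement and parallel levels, and inserting one piece at a time, we reduce to comparing two sites $e,e'$ for one profile $\sigma$. Choose a small third site $s$, disjoint from both. The complement $U$ of the discs of $e$ and $s$ in $\operatorname{int}X$ is connected.

Write $\sigma=\sum\sigma_i$ with very small supports. Move $\sigma_i$ to a fixed level parallel to $e$. By Lemma 3.1, an automorphism of $U$ carries it to a level parallel to $s$, centred on a fixed point. The reflection $R$ does not affect an insertion. Now move this piece to $s$ itself.

After doing this for each $i$, we have inserted at $s$ the sum of the centred translates of the $\sigma_i$. If the decomposition is fine enough for both $e$ and $e'$, we reach the same manifold from $e'$. ∎

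The next argument adapts Zylev's cancellation theorem [Zy].

**Proposition 3.3.** *If $X+\sigma\cong Y+\sigma$, then $X\cong Y$.*

*Proof.* Let $v=\operatorname{vol}X=\operatorname{vol}Y$, and choose $\epsilon$ with $(4\epsilon)^n\le v/2$. Insertions only increase the volume, so we may cancel $\sigma$ piece by piece. We may thus assume that $\sigma\le\epsilon$ and that its support lies in a cube of side $\epsilon$.

Let $W=X+\sigma\cong Y+\sigma$. Removing the two inserted regions leaves an open set of volume at least $v-\epsilon^n$, common to $X$, $Y$ and $W$. For small $\delta$ it contains at least $v/(2\delta^n)$ disjoint cubes of side $\delta$.

On the other hand, $\sigma$ is a sum of at most $(4\epsilon/\delta)^n$ profiles $\sigma_i\le\delta/2$, each supported inside a cube of side $\delta$. Give each $\sigma_i$ its own cube $Q\times[0,\delta]$, and replace this cube by $\{0\le y\le\delta-\sigma_i\}$. This produces manifolds $X^-,Y^-,W^-$.

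Both $X$ and $W^-$ are models of $X^-+\sigma$, so $X\cong W^-$. Likewise $Y\cong W^-$. ∎

Let $\mathcal K$ be the group of compactly supported integral functions on $\mathbb R^{n-1}$, modulo the relations $\sigma\sim\sigma\circ g$. Here $g$ is any isomorphism of open sets whose image contains the support of $\sigma$.

An integral function $\tau$ on a closed $(n-1)$-manifold $H$ has a class $\langle H,\tau\rangle\in\mathcal K$. It is obtained by decomposing $\tau$ into pieces supported in charts, and common refinements show that it is well defined.

For $\tau\ge0$ on the boundary of a manifold $W$, let $W^\tau$ be $W$ with the *layer* $\{(x,y):x\in\partial W,\ 0\le y\le\tau(x)\}$ attached. The top of the layer identifies $\partial W^\tau$ with $\partial W$.

**Lemma 3.4.** *The manifold $X+\sigma$ depends only on the class of $\sigma$ in $\mathcal K$. Replacing an $n$-dimensional submanifold $W\subset X$ by $W^\tau$ gives $X+\sigma$, with $\sigma$ of class $\langle\partial W,\tau\rangle$.*

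*Proof.* If $e$ is a site for a small profile $\alpha$, then $e\circ(g\times\mathrm{id})$ is a site for $\alpha\circ g$, with the same result. If $\sigma\sim\sigma'$, then $\sigma+\sum\alpha_i\circ g_i=\sigma'+\sum\alpha_i$ for some small profiles $\alpha_i$. Proposition 3.3 gives the first claim.

For the second, decompose $\tau$ into pieces supported in half-space charts of $W$. Adding one piece to the layer lengthens the vertical segments of its chart. This is the same as inserting the piece at a site parallel to $\partial W$. ∎

We next compute these classes by cutting and pasting, in the manner of [KKNO].

**Lemma 3.5.** *Let $A,A',D,D'$ be $(n-1)$-manifolds with a common boundary $S$, carrying integral functions which agree on $S$. Then*
$$\langle A\cup D\rangle+\langle A'\cup D'\rangle=\langle A\cup D'\rangle+\langle A'\cup D\rangle.\tag{3}$$

*Proof.* Write the function on $S$ as a signed sum of small pieces $\rho\ge0$. Extend each piece by $\max(\rho-Ny,0)$ in local collars of the four manifolds, with $y$ the collar coordinate and $N$ large. These extensions have the same class in all four unions.

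After subtracting them, we have a sum of functions, each living on one of the four manifolds and vanishing on $S$. Local collars show that the class of such a function does not depend on what is glued to the other side. ∎

**Lemma 3.6.** *To each polytope $C$ of dimension at most $n-1$ with an integral function $\tau$, one can assign $\phi(C,\tau)\in\mathcal K$, additive in $\tau$ and invariant under affine isomorphisms, so that*
$$2\langle H,\tau\rangle=\sum_C\phi(C,\tau)$$
*for every cell decomposition of every closed $(n-1)$-manifold $H$.*

*Proof.* Put $k=n-\dim C$, $w(1)=2$ and $w(2)=-1$. Define
$$\psi(C,\tau)=\sum_{a\in\{1,2\}^k}w(a_1)\cdots w(a_k)\,\big\langle\partial(C\times[0,a_1]\times\dots\times[0,a_k]),\tau\big\rangle .$$

Suppose a hyperplane cuts an $n$-polytope $\Pi$ into $\Pi_\pm$, along $\Pi_0$. Two applications of (3) give
$$\langle\partial\Pi_+\rangle+\langle\partial\Pi_-\rangle-\langle\partial\Pi\rangle=\langle\Pi_0\cup_\partial\Pi_0\rangle=2\langle\partial(\Pi_0\times[0,1])\rangle-\langle\partial(\Pi_0\times[0,2])\rangle .$$
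Hence $\psi(C)=\psi(C_+)+\psi(C_-)-\psi(C_0)$ whenever a hyperplane cuts $C$. Indicator functions satisfy the same relation, and the indicators of the closed cells of a hyperplane arrangement are linearly independent. So $\psi$ extends linearly to the span of the indicator functions.

Let $\phi(C,\tau)$ be its value on the relative interior of $C$. Then $\sum_C\phi(C,\tau)$ is invariant under subdivision and additive in $\tau$. It therefore suffices to treat $\tau$ supported inside a cube $Q$ of a chart. In that case the sum is $\psi(Q,\tau)$. This equals $2\langle H,\tau\rangle$, since $\partial(Q\times[0,a])$ carries two copies of $\tau$. ∎

## 4. The classification of integral manifolds

We now vary one of the scales $\varepsilon_i$ of Proposition 2.1. Put
$$\Delta(t)=\{0\le s_1\le\dots\le s_N\le t\}.$$
A *family over* a polyhedral complex $P$ is a subcomplex $Z_t\subset P\times\Delta(t)$ whose list of cells is independent of $t>0$, and which is a closed manifold. If $\delta\ge0$ is an integral function on $P$, define $Z_{t+\delta}$ by using the scale $t+\delta(p)$ over $p$.

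Fix $0<t_0<t$, and write $s_{N+1}=t+\delta$. In $Z_{t+\delta}$, put
$$W_k=\{s_k\le t_0\},\qquad H_k=\{s_k=t_0\},\qquad\tau_k=\min(\delta,\ s_{k+1}-t_0).$$
No vertex has $s_k=t_0$, so $W_k$ is a manifold with boundary $H_k$.

**Lemma 4.1.** *One obtains $Z_{t+\delta}$ from $Z_t$ by replacing a copy of $W_k$ by $W_k^{\tau_k}$, successively for $k=N,\dots,1$, compatibly with the maps to $P$. As $t$ varies, each $H_k$ is a family of scale $t-t_0$ over a fixed complex, on which $\tau_k$ and the map to $P$ are defined.*

*Proof.* Let $\kappa$ collapse the interval $[t_0,t_0+\delta]$: it is the identity below this interval and $s\mapsto s-\delta$ above it. Let $Z^k$ be the image of $Z_{t+\delta}$ when $\kappa$ is applied to $s_1,\dots,s_k$. Then $Z^0=Z_{t+\delta}$ and $Z^N=Z_t$. Both $Z^{k-1}$ and $Z^k$ contain $W_k$.

Take a point of $H_k$ and $0\le y\le\tau_k$. Raise by $y$ those of $s_1,\dots,s_k$ which equal $t_0$. The point stays in its closed cell, and in $Z^{k-1}$ only $s_k$ changes. Thus $Z^{k-1}$ contains the layer of thickness $\tau_k$ over $H_k$.

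Conversely, a point of $Z^{k-1}$ with $t_0\le s_k\le t_0+\delta$ and $s_k<s_{k+1}$ lies in this layer. To see this, replace $s_i$ by $\min(s_i,t_0)$ for $i\le k$. It follows that the closure of the rest of $Z^{k-1}$ meets $W_k^{\tau_k}$ only along the top of the layer. It also follows that $Z^{k-1}\to Z^k$ collapses exactly the vertical segments of the layer. This proves the first claim.

For the second, split each $s_i$ into $\min(s_i,t_0+\delta)$ and $\max(s_i-t_0-\delta,0)$. This subdivides each simplex into products of two simplices. The first coordinates, together with $p$, do not involve $t$ and determine $\tau_k$. The second coordinates lie in $\Delta(t-t_0)$. ∎

Let $S_h$ denote the shift $t\mapsto t+h$.

**Lemma 4.2.** *Let $I$ be an invariant of closed $d$-manifolds with an integral map to $P$. Suppose that it takes values in an abelian group and satisfies (3). Then $(S_h-1)^{d+1}I(Z_t)=0$ for every family over $P$ and every $h>0$.*

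*Proof.* For $d=0$ the family is constant. For $d>0$, let $H$ be a closed $(d-1)$-manifold over $P$, with a function $\tau\ge0$. Let $H[\tau]$ be the circle bundle over $H$ obtained by gluing the two ends of $\{0\le y\le2+\tau\}$. Then
$$I'(H,\tau)=I(H[\tau])-I(H[0])$$
satisfies (3) in dimension $d-1$.

Replacing $W$ by $W^\tau$ changes $I$ by $I'(\partial W,\tau)$. Indeed, by (3) the change does not depend on the complement of $W$, so we may first add a layer of thickness 1. We are then comparing layers of thickness $1+\tau$ and $1$. By (3) again, we may replace their common complement by another layer of thickness 1.

Lemma 4.1 with $\delta=h$ now gives $(S_h-1)I(Z_t)=\sum_kI'(H_k,\tau_k)$. We conclude by induction, since $t_0$ can be arbitrarily small. ∎

**Theorem 4.3.** *Let $X,Y$ be connected $n$-manifolds, $n\ge2$. Suppose that an isomorphism of their boundaries, which may be empty, extends to a PL homeomorphism. Then it extends to an isomorphism if and only if $E_X=E_Y$.*

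*Proof.* The condition is clearly necessary. Assume that it holds.

Apply Proposition 2.1 to $X\cup_\partial Y$. Varying the scales gives manifolds $X_\varepsilon,Y_\varepsilon$ with a common boundary, for all $\varepsilon\in\mathbb R_{>0}^r$. By (1), they have the same number of cells of each type. We first treat the case where all scales equal a large number $T$. We then lower them to their true values, one at a time.

**1. Equal scales.** Ordering the vertices triangulates the products of simplices compatibly, by unimodular simplices of scale $T$. The resulting triangulations have the same face numbers and agree on the boundary. By the relative form of Pachner's theorem [P, C], they are joined by bistellar moves fixing the boundary.

A move of type $j$ replaces $A*\partial D$ by $\partial A*D$, where $A$ and $D$ are simplices of dimensions $n-j$ and $j$. Compare both sides with $v*\partial A*\partial D$, where $v$ is a new vertex. If $j<n$, write $A=a*A'$. Then
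$$v*\partial A*\partial D=(v*A'*\partial D)\ \cup\ ([v,a]*\partial A'*\partial D).$$
The first part is a copy of $A*\partial D$. The second is a layer on its boundary, whose thickness is the barycentric coordinate of $v$, scaled by $T$. By Lemma 3.4,
$$v*\partial A*\partial D\cong(A*\partial D)+\sigma_j,$$
where $\sigma_j$ depends only on $n$, $j$ and $T$. For $j=n$ this holds with $\sigma_n=0$.

A move of type $j$ from $X'$ to $X''$ therefore gives $X'+\sigma_j\cong X''+\sigma_{n-j}$. If there are $m_j$ moves of type $j$, we obtain
$$X_\varepsilon+\sum m_j\sigma_j\cong Y_\varepsilon+\sum m_j\sigma_{n-j}.$$
A move of type $j$ changes the Ehrhart series of the triangulation by $(z^{j+1}-z^{n-j+1})/(1-z)^{n+2}$. The total change is zero, so $m_j=m_{n-j}$. Proposition 3.3 now gives $X_\varepsilon\cong Y_\varepsilon$.

**2. Changing one scale.** Call this scale $t$, and write $X_t,Y_t$ for the manifolds. Fix $h>0$. We show that $X_{t+2h}\cong Y_{t+2h}$ implies $X_t\cong Y_t$.

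Attach a collar $\partial X_t\times[0,2h]$ to each of $X_t$ and $Y_t$, and close both with a further copy of $X_t$. We get two families over the same complex, namely the product of $[0,2h]$ with the other simplices. Put $\delta=\max(h-u,0)$, where $u\in[0,2h]$ is the collar coordinate.

The layers of Lemma 4.1 are supported in $u\le h$, and the collar is itself a layer. Lemma 3.4 therefore gives
$$X_t+\sigma_X(t)\cong X_{t+h}\cup C_t,\qquad Y_t+\sigma_Y(t)\cong Y_{t+h}\cup C_t.\tag{4}$$
Here $C_t$ is the deformed collar, which is the same in both cases. The class of $\sigma_X(t)-\sigma_Y(t)$ is
$$e(t)=\sum_k\big(\langle H^X_k,\tau_k\rangle-\langle H^Y_k,\tau_k\rangle\big).$$

**3. The class $e(t)$.** Consider an open cell whose simplex factor has the distinct free coordinates $u_1<\dots<u_a$, and put $u_{a+1}=t+\delta$. On this cell, $\tau_k$ can be non-zero along $H_k$ only if $s_k=u_j$ and $s_{k+1}=u_{j+1}$ for some $j$. Each $j$ occurs for exactly one $k$. So the cell contributes the sets $\{u_j=t_0\}$, with the functions $\min(\delta,u_{j+1}-t_0)$.

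These contributions depend only on the type of the cell. The two families have the same cells, counted by type. Hence $2e(t)=0$ by Lemma 3.6.

By Lemmas 4.1 and 4.2, $(S_\eta-1)^ne=0$ for every $\eta>0$. Choose $2^b\ge n$ and $\eta=h/2^b$. Modulo 2 we have $(S_\eta-1)^{2^b}=S_h-1$. Thus $e(t+h)=e(t)$, and so $e(t)+e(t+h)=0$.

Apply (4) at $t$ and at $t+h$. If $X_{t+2h}\cong Y_{t+2h}$, we get
$$X_t+\sigma_X(t)+\sigma_X(t+h)\cong Y_t+\sigma_Y(t)+\sigma_Y(t+h).$$
The two total profiles have the same class. Lemma 3.4 and Proposition 3.3 give $X_t\cong Y_t$. ∎

**Corollary 4.4.** *Two $n$-balls, $n\ge2$, are isomorphic if and only if their counting polynomials are equal.*

*Proof.* If the polynomials agree, so do those of the boundary spheres, by (2). These spheres are isomorphic by Theorem 4.3, or, when $n=2$, because they are circles of equal length. The isomorphism extends to a PL homeomorphism by coning. Apply the theorem again. ∎

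## 5. Moment polytopes

It remains to find the counting polynomials of convex polytopes. Fix $\Lambda$, of dimension $r$. Its elements are dense among the real linear forms on $\operatorname{Hom}_{\mathbb Q}(\Lambda,\mathbb R)$. In particular, $\ell\in\Lambda$ can be a tiny positive number while $[\ell]$ is close to any prescribed form vanishing at $\iota$. So a very shallow cut can change the counting polynomial substantially.

A vertex is *smooth* if its primitive facet normals form a lattice basis. The lattice distances $z_i$ to these facets are then coordinates.

A *truncation* of $\mathbb R^d_{\ge0}$ is a family of convex subsets with bounded complement and constant combinatorial type. We require fixed integer normals, and constants which depend $\mathbb Q$-linearly on a parameter $\ell$ in an open cone. For sufficiently divisible $\ell$, the number of lattice points removed is a polynomial $c(\ell)$, without constant term. Let $c_j$ be its part of degree $j$. The basic example is
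$$\textstyle\sum z_i\ge\ell,\qquad c(\ell)=\binom{\ell+d-1}{d}.\tag{5}$$

The next lemma uses Fourier–Dedekind sums [BR]. For the related question of the signs of Ehrhart coefficients, see [LTX].

**Lemma 5.1.** *Let $1\le j\le d-2$ and choose a sign. There is a sequence of one-parameter truncations, each removing a subset of $\{\sum z_i\le2\ell\}$, for which $c_j(1)$ tends to infinity with that sign while $c_i(1)$ stays bounded for $i>j$.*

*Proof.* Put $m=d-j-1$. Let $r_1,\dots,r_m$ be distinct primes, or the negatives of such primes. For a large prime $N$, take weights $p_i$ equal to $N$, repeated $j+1$ times, and $N+r_1,\dots,N+r_m$. Cut by $\sum p_iz_i\ge N\ell$.

By the residue theorem, $c(\ell)$ is the sum, over roots of unity $\zeta$, of
$$\frac1N\operatorname{Res}_{u=0}\frac{e^{\ell u}\,w}{(1-w)\prod(1-w^{p_i})},\qquad w=\zeta e^{-u/N}.$$
Simple poles affect only the constant term. The contribution of $\zeta=1$ converges as $N\to\infty$. At any other multiple pole with $\zeta^N\ne1$, the order of $\zeta$ divides some $r_i-r_k\ne0$, so these contributions are bounded.

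The remaining poles have order $j+1$. Their contribution to $j!\,c_j(1)$ is
$$s_N=\frac1N\sum_{\zeta^N=1,\ \zeta\ne1}R(\zeta),\qquad R(w)=\frac{w}{(1-w)\prod(1-w^{r_i})}.$$
The poles of $R$ on the unit circle other than 1 are simple, and account for $O(\log N)$. Near 1,
$$R(e^v)=\alpha v^{-m-1}\big(1+\beta v+O(v^2)\big),\qquad\alpha=\frac{(-1)^{m+1}}{\prod r_i},\quad\beta=\frac{1-\sum r_i}2 .$$

Sum over $v=2\pi\sqrt{-1}\,k/N$ with $0<|k|<N/2$. The odd powers of $v$ cancel. We get $s_N\sim C\alpha N^m$ for odd $m$, and $s_N\sim C\alpha\beta N^{m-1}$ for even $m$, where $C\ne0$ depends only on $m$. In both cases, negating all the $r_i$ reverses the sign. ∎

Let $y=(y_1,\dots,y_{r-1})$ be a basis of the linear forms vanishing at $\iota$. Consider all polynomials $c(\ell(y))$, where $c$ comes from a truncation of $\mathbb R_{\ge0}^d$ and $\ell(y)$ is any real linear substitution. Let $\Gamma_d$ be the closure of this set.

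**Lemma 5.2.** *For $d\ge3$, $\Gamma_d$ contains every polynomial in $y$ of degree at most $d$ without constant term. The set $\Gamma_2$ contains every sum of a linear form and a positive semidefinite quadratic form.*

*Proof.* The set $\Gamma_d$ is closed under addition. Indeed, make the cut (5), place two truncations at two of the new vertices, and substitute 0 for the parameter of the first cut.

Suppose that $\Gamma_d$ contains all polynomials of degree less than $j$ without constant term. Take a real vector $\ell$ and a linear form $y_0$. After subtracting its terms of lower degree, $Nc(N^{-1/j}y_0\ell)$ tends to $c_j(\ell)y_0^j$. So this polynomial lies in $\Gamma_d$.

Since $j$-th powers span the forms of degree $j$, it suffices to obtain both signs of $c_j(\ell)$. Example (5) gives the positive sign, and gives both signs for odd $j$. This settles $d=2$. For $d\ge3$ and even $j$, the negative sign is obtained as follows.

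- If $j\le d-2$, use Lemma 5.1.
- If $j=d-1$, first cut with normal $w=(N-1,\dots,N-1,N)$, where $N>d$. Then cut the vertex with normals $e_1,\dots,e_{d-1},w$, using the normal $(1,\dots,1)=(e_1+\dots+e_{d-1}+w)/N$. If the new facet has volume $a$, each of its $d$ neighbours loses $a/N$. So the second cut increases the boundary volume. Substitute 0 for the first parameter.
- If $j=d$, so that $d\ge4$, make the cut (5) at depth $s$. Then cut along an edge of the new facet at depth $u$, using the sum of the adjacent normals. The volume removed is $\big(s^d+d\,su^{d-1}-(d-3)u^d\big)/d!$. Substitute $s=0$. ∎

These lemmas will give approximations. The next one, an elementary relative of the Hilbert–Kamke theorem, makes them exact. Let $\mathcal P$ be the space of real polynomials in $\theta$ of degree at most $n$ without constant term. Put $p(\ell)=\binom{[\ell]+n-1}{n}$ and $(\Psi_qE)(\theta)=E(q\theta)$.

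**Lemma 5.3.** *There is a non-empty bounded open set $O\subset\mathcal P$ each of whose rational points is a finite sum $\sum p(\ell_i)$ with $0<\ell_i\in\Lambda$.*

*Proof.* Let $\ell$ run over the non-negative integer combinations of a positive basis of $\Lambda$. The $p(\ell)$ generate a monoid $G_+$ and a group $G$. All homogeneous parts of $p$ of degrees $1,\dots,n$ are non-zero, so $G$ is a full lattice in $\mathcal P$. Both $G$ and $G_+$ are stable under $\Psi_2$.

Using fixed coset representatives for $G/\Psi_2G$, write any $g\in G$ as
$$g=\sum_{i<k}\Psi_2^ig_i+\Psi_2^kg_k .$$
If $\Psi_2^{-k}g$ lies in the unit ball, then $g_k$ is bounded independently of $k$. So all the digits $g_i$ belong to a fixed finite set. Choose $e\in G_+$ whose sum with each digit lies in $G_+$. For such $g$ we then have $g+\sum_{i\le k}\Psi_2^ie\in G_+$.

Let $O$ be the open unit ball around $\sum_{i\ge0}\Psi_2^{-i}e$, and let $b\in O$ be rational. Choose $k$ large, and an integer $m$ with $\Psi_mb\in G$ and $m/2^k$ close to 1. The above applies to $g=\Psi_mb-\sum_{i\le k}\Psi_2^ie$. Hence $\Psi_mb\in G_+$. Dividing the corresponding $\ell_i$ by $m$ represents $b$. ∎

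Call a polynomial $E=1+E_1+\dots+E_n$ *admissible* if $E_n(\iota)>0$, $E_{n-1}(\iota)>0$, and the Hessian of $E_n$ at $\iota$ has signature $(1,r-1)$. This is an open condition.

**Proposition 5.4.** *For $n\ge2$, every admissible $E\in\operatorname{Sym}\Lambda$ is the counting polynomial of an $n$-polytope.*

*Proof.* We first approximate any real admissible $E'$ near $E$, while keeping a smooth corner of uniform size.

Let $x$ be the multiple of $dE'_n(\iota)$ with $x(\iota)=1$. Then
$$E'=Vx^n+Ax^{n-1}+\sum_{a=0}^{n-2}x^ag_a(y),\qquad\deg g_a\le n-a .$$
Here $V,A>0$, and the quadratic part of $g_{n-2}$ is negative definite.

Any polytope can be made smooth by shallow cuts along its singular faces. The counting polynomial depends polynomially on the depths, up to and including depth zero [McM]. If the depths are small as linear forms, it changes as little as we wish. We smooth in this way after each operation below.

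**1. The terms $Vx^n+Ax^{n-1}$.** For the lattice $\mathbb Z^n+\mathbb Z(1,\dots,1)/N$, the unit cube has volume $N$ and its facets have volume 1. Smoothing it gives a rational smooth polytope $Q$ whose ratio $A^n/V^{n-1}$ is as small as we like.

Let $v$ be an edge direction at a vertex of $Q$. For $\alpha Q+\beta[0,v]$, this ratio tends to infinity with $\beta/\alpha$. So suitable real $\alpha,\beta>0$ give the required $V$ and $A$, with $\alpha$ bounded below for $E'$ near $E$. Replace $\alpha,\beta$ by elements of $\Lambda$ close to the forms $\alpha x,\beta x$.

The chosen vertex is still smooth. A corner $\{\sum z_i\le\rho\}$ at it meets no other facet, where $\rho>0$ is independent of $E'$. We reserve this corner, and make all later cuts along faces disjoint from it.

**2. The terms $x^ag_a(y)$.** Treat $a=n-2,\dots,0$ in turn. Choose a face $F$ of dimension $a$. Apply a truncation of $\mathbb R_{\ge0}^{n-a}$ to the distances $z$ from the facets containing $F$. Take its parameters in $\Lambda$, tiny as numbers and lying in the required cone, but close as linear forms to prescribed forms $\ell(y)$.

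Over each removed $z$ lies a polytope parallel to $F$, with the same normal fan. Its counting polynomial has degree $a$ in the constants of the current polytope, with leading part $V_F$. Summing over $z$, we see that the counting polynomial decreases by approximately
$$\operatorname{vol}(F)\,x^a\,c(\ell(y))+(\text{terms of lower degree in }x).$$
By Lemma 5.2 we can thus approximate the non-constant part of $g_a$. For $a=n-2$ this uses the negative definiteness of its quadratic part.

If $a\ge1$, we then correct $g_a(0)$ by applying Lemma 5.1 at a vertex, with $j=a$ and with $[\ell]$ close to $\epsilon x$. Choose $\epsilon$ so that $c_a(1)\epsilon^a$ is the required amount. Along the sequence $\epsilon\to0$, so the cut fits, and it hardly changes the coefficients of higher powers of $x$. If $a=0$, the constant term is already 1.

**3. Exact equality.** Let $O$ be as in Lemma 5.3, and let $q>0$ be a small rational number. Apply the preceding steps to a point $E'$ of $E+\Psi_qO$. We get a polytope $P$ over $\Lambda$ with $E_P-E\in\Psi_qO$. Hence $E_P-E=\sum p(\ell_i)$ with $\ell_i>0$. Looking at the linear terms shows that $\sum\ell_i=O(q)$, so we may assume that $\sum\ell_i<\rho$.

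At the reserved corner, impose the convex condition
$$z_1\ge\sum_i\max(\ell_i-z_2-\dots-z_n,\,0).$$
This lowers the counting polynomial by exactly $\sum p(\ell_i)$. ∎

**Theorem 5.5.** *Let $X$ be an $n$-ball, $n\ge2$, and let $\Lambda$ be the smallest subspace with $E_X\in\operatorname{Sym}\Lambda$. Then $X$ is isomorphic to a convex polytope if and only if the Hessian of $V_X$ at $\iota$ has signature $(1,\dim\Lambda-1)$.*

*Proof.* If the condition holds, then $E_X$ is admissible. Apply Proposition 5.4 and Corollary 4.4.

Conversely, let $P$ be a polytope with constants in $\Lambda'$. Each $P^\theta$ defines a real Cartier class on the projective toric variety of $P$. The map from $\theta$ to this class is linear and rational, and $E_P$ factors through it.

The image of this map contains the ample class of $P$. By the Hodge index theorem, the Hessian of the volume is non-degenerate on the image, with one positive square. The image is therefore $\operatorname{Hom}_{\mathbb Q}(\Lambda,\mathbb R)$ for the minimal $\Lambda$, and the condition follows. ∎

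**Theorem 5.6.** *Let an almost-toric system on a closed connected $(M^{2n},\omega)$, $n\ge2$, have a PL ball $B$ as its base.*

1. *An $n$-polytope $P$ is a moment polytope if and only if $E_P=E_B$.*
2. *If $q_\omega$ has signature $(1,\dim U_\omega-1)$, then a moment polytope exists.*
3. *If a moment polytope exists, then $q_\omega$ has exactly one positive square.*

*Proof.* The first point is Corollary 4.4.

By Proposition 2.4, $E_B\in\operatorname{Sym}\Lambda_\omega$, and the Hessian of $V_B$ is a positive multiple of $q_\omega$. Under the hypothesis of 2, the polynomial $E_B$ is admissible, so Proposition 5.4 applies.

For 3, this Hessian is the pull-back, by a surjection, of the one in Theorem 5.5. ∎

## 6. Examples

### 6.1 Rational and Kähler classes

If $[\omega]$ is proportional to a rational class, then $U_\omega$ is a line and the signature condition holds. So every such system over a PL ball has a moment polytope.

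Suppose that $[\omega]/2\pi$ is itself rational. Then $P$ can be taken rational. Applying a rational $\theta$ with $\theta(1)=1$ to the isomorphism $B\to P$ makes its constants rational too. For sufficiently divisible $k$, it then matches the points of $B$ whose normalised actions lie in $\frac1k\mathbb Z$ with the points of $P\cap\frac1k\mathbb Z^n$.

If $\omega$ is Kähler and $h^{2,0}=0$, the form $\int a^2[\omega]^{n-2}$ is Lorentzian on all of $H^2(M;\mathbb R)$. It is therefore Lorentzian on $U_\omega$. The same holds when $n=2$, since an almost-toric four-manifold over a disc is a rational surface [LS].

### 6.2 Two squares

Place squares of sides $a$ and $b$ next to each other, so that their union $X$ is a disc. Then $V_X=[a]^2+[b]^2$.

If $a/b$ is rational, $X$ is isomorphic to a convex polygon. If $a/b$ is irrational, the Hessian has two positive squares, and $X$ is isomorphic to no convex polygon. So the obstruction in Theorem 5.5 does occur.

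## 7. Final remarks

We have not decided whether the signature condition can fail for an almost-toric system over a ball. A counterexample would need $n\ge3$ and $\dim U_\omega\ge2$. When $q_\omega$ is degenerate, Theorem 5.6 leaves a gap between its necessary and its sufficient condition. Theorem 5.5 still decides the question in terms of $E_B$.

The cuts produced here are not canonical, and we give no bound on their number. By Theorem 5.6, the set of all moment polytopes records exactly $E_B$. A classification of systems in the manner of [PV] must therefore also retain the cuts and the singular values.

Finally, the nature of the singularities was used only in Proposition 2.4. Corollary 4.4 and Theorem 5.5 apply to any singular Lagrangian fibration whose action variables make the base a polyhedral ball.
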